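\documentclass[a4paper]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\lambda}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\Sp}{\mathcal S}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cp}{cap}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[A transport proof for a spectral problem with Riesz repulsion]{A short transport proof of the minimality of the ball for a spectral problem with Riesz repulsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mazzoleni and Ruffini proved that, at fixed volume, only balls minimize the sum of the first Dirichlet eigenvalue and a small multiple of a Riesz energy. We give a short proof of this theorem, in which the Brenier map serves as a test field for the torsion energy. No free boundary regularity, surgery or previously known stability estimate is used. The argument also removes the equiboundedness assumption from their result on the torsion energy.
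\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection*{Foreword}
Let $N\ge2$. This note is about the functionals
\[
\Sp(\Om)+\eps V_\alpha(\Om),\qquad V_\alpha(\Om):=\int_\Om\int_\Om\frac{dx\,dy}{|x-y|^{N-\alpha}},
\]
where $\Om\subset\R^N$ has prescribed volume and $\Sp$ stands for the first Dirichlet eigenvalue $\la_1$ or for the torsion energy $E$. The ball is the best shape for the first term, by the Faber-Krahn and Saint-Venant inequalities, and the worst shape for the second, by the Riesz rearrangement inequality. To show that it minimizes the sum for small $\eps$, one has to bound what a set gains in Riesz energy by a multiple of what it loses in $\Sp$.

\subsection*{Motivation and background}
The problem was introduced by Mazzoleni and Ruffini \cite{mr} as a spectral counterpart of the liquid drop model, for which see \cite{km,julin}. Their proof of the minimality of the ball relies on the sharp quantitative Faber-Krahn and Saint-Venant inequalities of Brasco, De Philippis and Velichkov \cite{bdv}, which bound the loss in $\Sp$ from below by the square of the Fraenkel asymmetry. These inequalities are not enough by themselves: moving a small volume $t$ far away from the ball lowers $V_\alpha$ by an amount of order $t$, while the squared asymmetry is of order $t^2$. The proof in \cite{mr} therefore constructs minimizers of a penalized problem in a large ball, shows by free boundary regularity that they are nearly spherical, and applies a second order expansion. A surgery argument then removes the confinement, for $\la_1$ only.

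The inequalities of \cite{bdv} were themselves obtained through free boundary regularity. Guerra, Machado and Ramos \cite{gmr} have recently given a more direct proof, extended to the fractional setting in \cite{gnr,cch}. It applies the strong quantitative isoperimetric inequality \cite{fj,hl} to the level sets of the torsion function, and its conclusion is again stated in terms of the Fraenkel asymmetry. The proof below uses none of these results.

\subsection{Main results}
All competitors are open or, more generally, quasi-open sets, possibly unbounded. Uniqueness is meant up to translations and sets of zero capacity. The first statement is \cite[Theorem~1.1]{mr}.

\begin{theorem}\label{thm:la}
Given $N\ge2$ and $\alpha\in(1,N)$, there is $\eps_{\la_1}(N,\alpha)>0$ such that, whenever $\eps\le\eps_{\la_1}$, the only solution of
\[
\min\big\{\la_1(\Om)+\eps V_\alpha(\Om):\Om\subset\R^N,\ |\Om|=1\big\}
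\]
is the ball of measure one.
\end{theorem}

The second statement is proved in \cite[Theorem~1.2]{mr} for subsets of a fixed ball, with a threshold depending on its radius. The removal of this restriction is left open there.

\begin{theorem}\label{thm:tor}
Given $N\ge2$ and $\alpha\in(1,N)$, there is $\eps_E(N,\alpha)>0$ such that, whenever $\eps\le\eps_E$, the only solution of
\[
\min\big\{E(\Om)+\eps V_\alpha(\Om):\Om\subset\R^N,\ |\Om|=1\big\}
\]
is the ball of measure one.
\end{theorem}

Both follow from one stability estimate. Let $B$ be the open ball of radius one centered at the origin, let $h(x):=\min\{|x|^2-1,1\}$, and for $|\Om|=|B|$ set
\begin{equation}\label{eq:D}
\D(\Om):=\inf_{a\in\R^N}\int_{(\Om-a)\Delta B}|h|=\inf_{a\in\R^N}\Big(\int_{\Om-a}h-\int_Bh\Big).
\end{equation}

\begin{theorem}\label{thm:stab}
Given $N\ge2$, there is $\sigma=\sigma(N)>0$ such that every quasi-open set $\Om\subset\R^N$ with $|\Om|=|B|$ satisfies
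\[
E(\Om)-E(B)\ge\sigma\,\D(\Om),\qquad \la_1(\Om)-\la_1(B)\ge\sigma\,\D(\Om).
\]
\end{theorem}

\begin{remark}
The quantity $\D$ is a truncated variant of the weighted asymmetry of \cite[Section~4]{bdv}, where an estimate of this type is obtained for equibounded sets by means of regularity theory. Since $\D$ controls the squared Fraenkel asymmetry, see \eqref{eq:DA}, our proof of Theorem~\ref{thm:stab} is also a new proof of the sharp quantitative Saint-Venant and Faber-Krahn inequalities.
\end{remark}

\subsection{Outline of the proof and structure of the paper}
Apart from textbook facts, we use two classical theorems, neither of which is a stability statement: the existence of the Brenier map with its Jacobian equation and, only to pass from $E$ to $\la_1$, the Kohler-Jobin inequality.

\medskip
{\bf Strategy of the proof.}
Every vector field $X$ with $\dv X\ge N$ in $\Om$ gives the bound $2N^2E(\Om)\ge-\int_\Om|X|^2$. The Brenier map $T$ from $\Om$ to $B$ is such a field, and it yields exactly $E(\Om)\ge E(B)$. The main observation is that $X=T+s(T-x)$ is admissible too, for every $s\ge0$. Suppose that $\Om$ is bounded and write $Z(y)=T^{-1}(y)-y$. This choice of $X$ gives
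\[
2N^2\big(E(\Om)-E(B)\big)\ge 2s\int_By\cdot Z-s^2\int_B|Z|^2,
\qquad\text{while}\qquad
\int_\Om|x|^2-\int_B|y|^2=2\int_By\cdot Z+\int_B|Z|^2 .
\]
Thus it suffices to show that $\int_By\cdot Z\ge c\int_B|Z|^2$ after a translation. This comes from a Poincar\'e inequality on the ball, so the regularity of $\Om$ plays no role. To get constants independent of the diameter, we replace $x$ by its projection on a large ball. Finally, $V_\alpha(B)-V_\alpha(\Om)\le C\D(\Om)$ because the Riesz kernel is positive definite.

\medskip
{\bf Borrowed ideas.}
Integrating by parts against a transport map goes back to Gromov's proof of the isoperimetric inequality; see \cite{cnv} for Sobolev inequalities and \cite{fmp} for stability. The remainder in the arithmetic-geometric mean inequality is combined with a Poincar\'e inequality in \cite{fmp}, and in the work of Barthe and Kolesnikov \cite{bk} and Cordero-Erausquin \cite{ce} on transport inequalities. Proposition~\ref{prop:coer} follows that scheme. The use of the Kohler-Jobin inequality is taken from \cite{bdv,mr}, and Lemma~\ref{le:riesz} adapts an argument of Julin \cite{julin} for the Coulomb kernel. To our knowledge, the use of the field $T+s(T-x)$ and of its truncation is new.

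\medskip
{\bf Plan of the paper.}
Section~\ref{sec:setting} fixes the notation and states the two external results. Section~\ref{sec:field} constructs the test field and Section~\ref{sec:coer} proves the estimate on the ball. Theorem~\ref{thm:stab} is proved in Section~\ref{sec:stab}, and Theorems~\ref{thm:la} and~\ref{thm:tor} in Section~\ref{sec:main}.

\section{Setting, notation and preliminary results}\label{sec:setting}

We write $B_r$ for the open ball of radius $r$ centered at the origin, so that $B=B_1$, and we set $\omega_N=|B|$. The operator norm of a matrix $A$ is denoted by $\|A\|$.

\subsection{The functionals}
A set $\Om$ is quasi-open if there are open sets $U$ of arbitrarily small $H^1$-capacity, hence of arbitrarily small measure, such that $\Om\cup U$ is open. The space $H^1_0(\Om)$ consists of the functions in $H^1(\R^N)$ that vanish quasi-everywhere outside $\Om$, and $\Om$ agrees up to zero capacity with $\{u>0\}$ for some $u\in H^1_0(\Om)$; see \cite{hp} for background. For $0<|\Om|<\infty$ one sets
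\[
E(\Om):=\min_{u\in H^1_0(\Om)}\Big(\frac12\int|\nabla u|^2-\int u\Big),\qquad
\la_1(\Om):=\min_{u\in H^1_0(\Om)\setminus\{0\}}\frac{\int|\nabla u|^2}{\int u^2}.
\]
Replacing $u$ by $|u|$, we may restrict both minima to $u\ge0$. The minimizer for $E(B)$ is $w/N$, where
\[
w(y):=\frac{1-|y|^2}{2},\qquad y\in B,
\]
and therefore
\begin{equation}\label{eq:EB}
E(B)=-\frac1{2N^2}\int_B|y|^2\,dy=-\frac{\omega_N}{2N(N+2)}.
\end{equation}

\begin{theorem}[Kohler-Jobin inequality \cite{kj,brasco}]\label{thm:KJ}
If $\Om\subset\R^N$ is open and $0<|\Om|<\infty$, then
\[
\la_1(\Om)\,|E(\Om)|^{\frac2{N+2}}\ge\la_1(B)\,|E(B)|^{\frac2{N+2}}.
\]
\end{theorem}

We turn to $\D$. The two expressions in \eqref{eq:D} agree because $h<0$ in $B$ and $h\ge0$ outside. Since $|h|\le1$, we have $\D\le2\omega_N$ and $|\D(\Om)-\D(\Om')|\le|\Om\Delta\Om'|$. Moreover, there is $C=C(N)\ge\omega_N$ such that $|\{|h|<\tau\}|\le C\tau$ for $\tau\in[0,1]$. Hence $\int_U|h|\ge\tau(|U|-C\tau)$ for every measurable $U$. Taking $U=(\Om-a)\Delta B$ and $\tau=|U|/(2C)$, we obtain
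\begin{equation}\label{eq:DA}
\D(\Om)\ge\frac1{4C}\min_{a\in\R^N}|(\Om-a)\Delta B|^2 .
\end{equation}
The minimum exists because $|(\Om-a)\Delta B|$ is continuous in $a$ and tends to its supremum $2\omega_N$ at infinity.

\subsection{The Brenier map}
We say that a map $S$ \emph{transports} $U$ onto $U'$ if $\int_Uf\circ S=\int_{U'}f$ for every bounded Borel function $f$. Recall that, on an open set where a convex function $\psi$ is finite, its distributional Hessian $D^2\psi$ is a locally finite measure with values in the positive semidefinite matrices. We denote by $\nabla^2\psi$ the density of its absolutely continuous part. The singular part is positive semidefinite as well.

\begin{theorem}[Brenier \cite{brenier}, McCann \cite{mc95,mc97}; see {\cite[Theorems~2.32 and~4.8]{villani}}]\label{thm:brenier}
Let $U,U'\subset\R^N$ be measurable sets with $0<|U|=|U'|<\infty$. There is a convex function $\psi\colon\R^N\to\R\cup\{+\infty\}$, finite and differentiable a.e.\ in $U$, whose gradient transports $U$ onto $U'$. Every such function satisfies $\det\nabla^2\psi=1$ a.e.\ in $U$.
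\end{theorem}

We call $\nabla\psi$ the Brenier map from $U$ to $U'$. When $U=B$, convexity forces $\psi$ to be finite on all of $B$.

Let $\M$ be the set of symmetric positive definite matrices $A$ with $\det A\ge1$. It is closed, it is convex by concavity of $\log\det$, and it is stable under addition of positive semidefinite matrices. We shall use the arithmetic-geometric mean inequality in the form
\begin{equation}\label{eq:amgm}
\tr A-N\ge F(\|A-I\|)\quad\text{for }A\in\M,\qquad\text{where }F(t):=\frac{t^2}{2(1+t)}.
\end{equation}
Indeed, if $1+t_1,\dots,1+t_N$ are the eigenvalues of $A$, then
\[
\sum_it_i\ge\sum_i\big(t_i-\log(1+t_i)\big)=\sum_i\int_0^{t_i}\frac{r\,dr}{1+r}\ge\sum_iF(|t_i|).
\]
Note that $F$ is convex, increasing and unbounded on $[0,\infty)$, and $F(0)=0$.

\section{A lower bound for the torsion energy}\label{sec:field}

The following lemma turns any bounded $1$-Lipschitz map into a remainder term for the Saint-Venant inequality.

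\begin{lemma}\label{le:field}
Let $\Om$ be quasi-open with $|\Om|=\omega_N$, and let $S=\nabla\psi$ be the Brenier map from $B$ to $\Om$. Let $Y\colon\R^N\to\R^N$ be bounded and $1$-Lipschitz, and set $Z(y):=Y(S(y))-y$. Then, for every $s\ge0$,
\[
2N^2\big(E(\Om)-E(B)\big)\ge2s\int_By\cdot Z\,dy-s^2\int_B|Z|^2\,dy.
\]
\end{lemma}

\begin{proof}
The function $\varphi(x):=\sup_{y\in B}\,(x\cdot y-\psi(y))$ is finite, convex and $1$-Lipschitz on $\R^N$. Set $T:=\nabla\varphi$. If $\psi$ is differentiable at $y\in B$, then $y$ is a subgradient of $\varphi$ at $S(y)$. As null sets have null preimage under $S$, it follows that $T(S(y))=y$ for a.e.\ $y\in B$. In particular $T$ transports $\Om$ onto $B$, so $\nabla^2\varphi\in\M$ a.e.\ in $\Om$ by Theorem~\ref{thm:brenier}. By \eqref{eq:amgm} and the Lipschitz bound on $Y$,
\[
\dv T\ge N\chi_\Om,\qquad\dv Y\le N\qquad\text{as distributions on }\R^N.
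\]

Let $u\in H^1_0(\Om)$ be nonnegative. Both $u$ and $\nabla u$ vanish a.e.\ outside $\Om$, so $u\in W^{1,1}(\R^N)$, and $u$ is a limit in that space of nonnegative functions of $C_c^\infty(\R^N)$. Since $T$ and $Y$ are bounded, we may test the two inequalities with $u$. For $X:=(1+s)T-sY$ this gives
\[
-\int_\Om X\cdot\nabla u\ge(1+s)N\int u-sN\int u=N\int u.
\]
Consequently
\[
\frac12\int|\nabla u|^2-\int u\ge\int_\Om\Big(\frac12|\nabla u|^2+\frac1NX\cdot\nabla u\Big)\ge-\frac1{2N^2}\int_\Om|X|^2=-\frac1{2N^2}\int_B|y-sZ|^2\,dy,
\]
where the last equality holds because $X(S(y))=y-sZ(y)$ a.e. It remains to minimize in $u$, expand the square and use \eqref{eq:EB}.
\end{proof}

\section{A coercivity result for the Brenier map}\label{sec:coer}

We now show that, for a suitable $Y$, the linear term in Lemma~\ref{le:field} controls the quadratic one. We begin with the averaging over segments behind the Poincar\'e inequality on convex sets. As in the weighted inequalities of \cite{bs}, one gains a factor that vanishes at the boundary.

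\begin{lemma}\label{le:segments}
There is $C_0=C_0(N)>0$ such that, for every Borel function $g\ge0$ on $B$,
\[
\int_B\int_B\int_0^1g\big((1-t)x+ty\big)\,dt\,dx\,dy\le C_0\int_Bwg.
\]
\end{lemma}

\begin{proof}
By symmetry, the left-hand side is twice the integral over $t\le1/2$. For fixed $t\le1/2$ and $y$, change variable from $x$ to $z=(1-t)x+ty\in B$, so that $dx\le2^Ndz$. With $e=z/|z|$ we have $|z|=z\cdot e\le1-t+t\,y\cdot e$, that is,
\[
t\le\frac{1-|z|}{1-y\cdot e}\le\frac{2w(z)}{1-y\cdot e}.
\]
Integrating first in $t$ and then in $y$, we get the claim with
\[
C_0=2^{N+2}\int_B\frac{dy}{1-y_1}=2^{N+2}\omega_{N-1}\int_{-1}^1\frac{(1-r^2)^{\frac{N-1}2}}{1-r}\,dr,
\]
which is finite because $N\ge2$.
\end{proof}

\begin{proposition}\label{prop:coer}
For every $m>0$ there are $R\ge5$ and $c_0>0$, depending only on $N$ and $m$, with the following property. Let $|\Om|=\omega_N$ and $|\Om\cap B|\ge m$. Let $S=\nabla\psi$ be the Brenier map from $B$ to $\Om$, and let $\Pi$ be the nearest point projection onto $\overline{B_R}$. Then there is $b\in B_2$ such that $Z(y):=\Pi(S(y))-b-y$ satisfies
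\[
\int_By\cdot Z\,dy\ge c_0\int_B|Z|^2\,dy.
\]
\end{proposition}

\begin{proof}
Fix $L\ge1$ with $mF(L)\ge NC_0$, and let $R:=2L+3$. Define
\[
\xi(y):=S(y)-y,\qquad d(x,y):=\min\Big\{\frac{|\xi(y)-\xi(x)|}2,\,L\Big\},
\]
\[
K:=\{x\in B:|S(x)|<1\},\qquad G:=\{y\in B:|S(y)|\ge R\},
\]
\[
J:=\int_K\int_BF(d(x,y))\,dy\,dx,\qquad Q:=\int_By\cdot\big(\Pi(S(y))-y\big)\,dy.
\]
Observe that $|\xi|<2$ on $K$. In the first two steps we prove that
\begin{equation}\label{eq:claim}
J\le C_0\Big(Q+\frac N2|G|\Big).
\end{equation}

\smallskip
{\bf Step 1. Smooth maps.}
We first prove \eqref{eq:claim} with $S$ replaced by any map in $C^1(\overline B;\R^N)$ such that $\nabla S\in\M$ everywhere. Let
\[
g:=F(\|\nabla S-I\|)\,\chi_{B\setminus G}.
\]
Where $|S|<R$ we have $\dv(\Pi\circ S)=\tr\nabla S\ge N+g$ by \eqref{eq:amgm}. Where $|S|>R$ we have $\dv(\Pi\circ S)=\tr(\nabla\Pi(S)\nabla S)\ge0$, since both factors are symmetric and positive semidefinite. The set $\{|S|=R\}$ is null, as $S$ is a local diffeomorphism. Now $\Pi\circ S$ is Lipschitz, $\nabla w=-y$, $0\le w\le1/2$, and $w=0$ on $\partial B$. Integrating by parts,
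\begin{equation}\label{eq:Q}
Q=\int_Bw\,\big(\dv(\Pi\circ S)-N\big)\ge\int_Bwg-\frac N2|G|.
\end{equation}

Next let $x\in K$, $y\in B$ and $z_t:=(1-t)x+ty$. Let $\tau$ be the first $t\in[0,1]$ with $|\xi(z_t)-\xi(x)|=2L$, and let $\tau=1$ if there is none. For $t\le\tau$ we have $|S(z_t)|\le|z_t|+|\xi(x)|+2L<R$, so $z_t\notin G$. Since $|x-y|\le2$,
\[
d(x,y)\le\frac{|\xi(z_\tau)-\xi(x)|}2\le\int_0^1\|\nabla S(z_t)-I\|\,\chi_{B\setminus G}(z_t)\,dt.
\]
Jensen's inequality gives $F(d(x,y))\le\int_0^1g(z_t)\,dt$, and then $J\le C_0\int_Bwg$ by Lemma~\ref{le:segments}. Together with \eqref{eq:Q}, this proves \eqref{eq:claim}.

\smallskip
{\bf Step 2. Approximation.}
We return to the Brenier map. For $k\ge3$, let $\rho_k$ be a standard mollifier supported in $B_{1/k}$, let $r_k:=1-2/k$, and set
\[
S_k(y):=r_k^{-1}(S*\rho_k)(r_ky),\qquad y\in\overline B.
\]
These maps are smooth. By Theorem~\ref{thm:brenier}, the matrix $\nabla S_k(y)=(D^2\psi*\rho_k)(r_ky)$ is an average of elements of $\M$ plus a positive semidefinite matrix, so it belongs to $\M$. Hence \eqref{eq:claim} holds for $S_k$. The gradient of a convex function is continuous on the set where it exists, so $S_k\to S$ a.e.\ in $B$. The sets $\{|S|=1\}$ and $\{|S|=R\}$ are null, because $S$ transports $B$ onto $\Om$. Thus the uniformly bounded integrands defining $J$, $Q$ and $|G|$ converge a.e., and \eqref{eq:claim} passes to the limit.

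\smallskip
{\bf Step 3. Choice of $b$.}
We have $|K|=|\Om\cap B|\ge m$. If $x\in K$ and $y\in G$, then $|\xi(y)-\xi(x)|\ge R-3=2L$, so $d(x,y)=L$. Therefore $J\ge mF(L)|G|\ge NC_0|G|$, and \eqref{eq:claim} yields $J\le2C_0Q$. We can then pick $x\in K$ with
\[
\int_BF(d(x,y))\,dy\le\frac{J}{|K|}\le\frac{2C_0}m\,Q,
\]
and we set $b:=\xi(x)\in B_2$. Since $\int_By\,dy=0$, we have $\int_By\cdot Z=Q$. Since $|y+b|<R$ for $y\in B$, we have $Z(y)=\Pi(S(y))-\Pi(y+b)$. As $\Pi$ is $1$-Lipschitz and $R\le5L$, this gives
\[
|Z(y)|\le\min\{|\xi(y)-b|,\,2R\}\le10\,d(x,y).
\]
Finally, $d\le L$ and $L\ge1$ imply $d^2\le4LF(d)$. Hence $\int_B|Z|^2\le800LC_0\,Q/m$, which is the claim.
\end{proof}

\section{Proof of Theorem~\ref{thm:stab}}\label{sec:stab}

\begin{proof}[Proof of Theorem~\ref{thm:stab} for the torsion energy]
Tile $\R^N$ with cubes of side $\ell:=1/(2N)$, and let $m:=\ell^N/2$.

\smallskip
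{\bf Case 1: $|\Om\cap P|\le m$ for every cube $P$ of the tiling.}
Let $u\in H^1_0(\Om)$ and let $u_P$ be its mean on $P$. By the Cauchy-Schwarz inequality, $|P|u_P^2\le\frac12\int_Pu^2$. The Poincar\'e inequality on a cube then gives
\[
\frac12\int_Pu^2\le\int_P(u-u_P)^2\le\frac{\ell^2}{\pi^2}\int_P|\nabla u|^2.
\]
Summing over the cubes, we find $\int u\le\omega_N^{1/2}\|u\|_{L^2}\le\omega_N^{1/2}\ell\,\|\nabla u\|_{L^2}$. By \eqref{eq:EB} it follows that
\[
E(\Om)\ge-\frac{\omega_N\ell^2}2=-\frac{\omega_N}{8N^2}\ge\frac{E(B)}2.
\]
So $E(\Om)-E(B)\ge|E(B)|/2$, which suffices because $\D(\Om)\le2\omega_N$.

\smallskip
{\bf Case 2: $|\Om\cap P|>m$ for some cube $P$.}
After a translation, $P$ is centered at the origin, so $P\subset B$ and $|\Om\cap B|\ge m$. Take $R,c_0,\Pi,b,Z$ from Proposition~\ref{prop:coer}, and let $Q=\int_By\cdot Z$. Lemma~\ref{le:field} with $Y=\Pi-b$ and $s=c_0$ gives
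\begin{equation}\label{eq:low}
2N^2\big(E(\Om)-E(B)\big)\ge2c_0Q-c_0^2\int_B|Z|^2\ge c_0Q.
\end{equation}
On the other hand, $h(S(y)-b)\le|y+Z(y)|^2-1$. Indeed, if $|S(y)|\le R$ then $y+Z(y)=S(y)-b$; otherwise $|y+Z(y)|\ge R-2\ge3$, while $h\le1$. Since $S-b$ transports $B$ onto $\Om-b$,
\begin{equation}\label{eq:up}
\D(\Om)\le\int_B\big(h(S(y)-b)-h(y)\big)\,dy\le\int_B\big(|y+Z|^2-|y|^2\big)\,dy\le\Big(2+\frac1{c_0}\Big)Q.
\end{equation}
As $c_0$ depends only on $N$, the claim follows from \eqref{eq:low} and \eqref{eq:up}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stab} for the first eigenvalue]
Suppose first that $\Om$ is open. Let $r:=E(\Om)/E(B)>0$ and $\vartheta:=2/(N+2)$. By Theorem~\ref{thm:KJ} and the convexity of $r\mapsto r^{-\vartheta}$,
\[
\frac{\la_1(\Om)}{\la_1(B)}-1\ge r^{-\vartheta}-1\ge\vartheta(1-r)=\frac{\vartheta}{|E(B)|}\big(E(\Om)-E(B)\big).
\]
The estimate for $\la_1$ thus follows from the one for $E$, after decreasing $\sigma$ if necessary.

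If $\Om$ is only quasi-open, choose open sets $\Om_k\supset\Om$ with $|\Om_k\setminus\Om|\to0$, and $t_k\to1$ with $|t_k\Om_k|=\omega_N$. Then
\[
t_k^{-2}\la_1(\Om)\ge\la_1(t_k\Om_k)\ge\la_1(B)+\sigma\D(t_k\Om_k).
\]
Since $|(t_k\Om_k)\Delta\Om|\to0$, we have $\D(t_k\Om_k)\to\D(\Om)$, and we conclude by letting $k\to\infty$.
\end{proof}

\section{Proof of Theorems~\ref{thm:la} and~\ref{thm:tor}}\label{sec:main}

It remains to estimate the Riesz energy. This is the only place where $\alpha>1$ is used.

\begin{lemma}\label{le:riesz}
Let $\alpha\in(1,N)$. There is $C_1=C_1(N,\alpha)>0$ such that every measurable set $\Om$ with $|\Om|=\omega_N$ satisfies
\[
V_\alpha(B)-V_\alpha(\Om)\le C_1\D(\Om).
\]
\end{lemma}

\begin{proof}
Since $1<\alpha<N$, the kernel $|\cdot|^{\alpha-N}$ and its distributional gradient belong to $L^1+L^\infty$. The radial function $v:=\chi_B*|\cdot|^{\alpha-N}$ is therefore bounded and Lipschitz. If $v_0$ denotes its value on $\partial B$, then for some $C=C(N,\alpha)$
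\[
|v(x)-v_0|\le C\min\big\{\big||x|-1\big|,1\big\}\le C|h(x)|.
\]
Let $f:=\chi_\Om-\chi_B$. We expand
\[
V_\alpha(\Om)=V_\alpha(B)+2\int fv+\iint\frac{f(x)f(y)}{|x-y|^{N-\alpha}}\,dx\,dy,
\]
where all integrals converge absolutely. The last term is nonnegative, because $|z|^{\alpha-N}$ is a positive multiple of $\int_0^\infty t^{\frac{N-\alpha}2-1}e^{-t|z|^2}dt$ and Gaussians have positive Fourier transform. As $\int f=0$, we get
\[
V_\alpha(B)-V_\alpha(\Om)\le-2\int f\,(v-v_0)\le2C\int_{\Om\Delta B}|h|.
\]
Applying this to all translates of $\Om$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:la} and~\ref{thm:tor}]
Let $\Sp$ be $\la_1$ or $E$. Under dilations, $\la_1$, $E$ and $V_\alpha$ are homogeneous of degrees $-2$, $N+2$ and $N+\alpha$. We may therefore use the constraint $|\Om|=\omega_N$ instead of $|\Om|=1$: this only multiplies $\eps$ by a positive constant depending on $N$ and $\alpha$.

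Let $0\le\eps\le\sigma/(2C_1)$. By Lemma~\ref{le:riesz} and Theorem~\ref{thm:stab},
\[
\eps\big(V_\alpha(B)-V_\alpha(\Om)\big)\le\frac\sigma2\D(\Om)\le\frac12\big(\Sp(\Om)-\Sp(B)\big).
\]
The same holds for $\eps<0$, since the left-hand side is then nonpositive by the Riesz rearrangement inequality. Hence
\[
\big(\Sp(\Om)+\eps V_\alpha(\Om)\big)-\big(\Sp(B)+\eps V_\alpha(B)\big)\ge\frac12\big(\Sp(\Om)-\Sp(B)\big)\ge\frac\sigma2\D(\Om)\ge0,
\]
and $B$ is a minimizer.

If $\Om$ is any minimizer, the last chain of inequalities shows that $\Sp(\Om)=\Sp(B)$ and $\D(\Om)=0$. By \eqref{eq:DA}, after a translation $|\Om\Delta B|=0$. A function of $H^1(\R^N)$ that vanishes a.e.\ outside $B$ belongs to $H^1_0(B)$, so $H^1_0(\Om)\subset H^1_0(B)$. Since $\Om$ is, up to zero capacity, the positivity set of a function in $H^1_0(\Om)$, we get $\cp(\Om\setminus B)=0$. Moreover, a function attaining $\Sp(\Om)$ also attains $\Sp(B)$. It is thus the torsion function or a first eigenfunction of $B$, and it has no zeros in $B$. As it vanishes quasi-everywhere outside $\Om$, we conclude that $\cp(B\setminus\Om)=0$.
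\end{proof}

\end{document}
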